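\documentclass[12pt,a4paper]{article}

\usepackage{amssymb}
\usepackage{amsmath,amsthm}
\usepackage{geometry}

\def\RR{{\mathbb{R}}}
\def\ZZ{{\mathbb{Z}}}
\def\QQ{{\mathbb{Q}}}
\def\KK{{\mathbb{K}}}

\numberwithin{equation}{section}

\newcommand{\codim}{\mathop{\rm codim}\nolimits}
\newcommand{\spn}{\mathop{\rm span}\nolimits}
\newcommand{\ncrank}{\mathop{\rm nc\mbox{-}rank}}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}

\title{Computing the nc-rank in $O(mn^{\omega+1})$ time via multiscale greedy cancellation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the cost of computing the noncommutative rank $r$ of
\[
A = A_1 x_1 + A_2 x_2 + \cdots + A_m x_m,
\]
where the $A_i$ are $n \times n$ matrices over a field $\KK$.
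We give a deterministic algorithm, valid over every field, that finds $r$ and an optimal
pair of vanishing subspaces in $O(m(n^{\omega}\log (r+2) + r^{\omega+1}))$ field operations,
where $\omega>2$ is an exponent of matrix multiplication.
In particular, $O(mn^{\omega+1})$ operations suffice.
The same algorithm gives a $(1+\epsilon)$-approximation in $O(mn^{\omega}/\epsilon)$ operations.
It cancels two chains of subspaces against each other greedily,
at a scale chosen from the dimension of the subquotient in which the cancellation takes place.
Over $\QQ$, all subspaces that occur have polynomial bit-length.
\end{abstract}

\section{Introduction}
This paper is about the time needed to find the rank of a {\em linear symbolic matrix}
\begin{equation}\label{eqn:A}
A = A_1 x_1 + A_2 x_2 + \cdots + A_m x_m \qquad (A_i \in \KK^{n \times n})
\end{equation}
over a field $\KK$.
For commuting variables this is Edmonds' problem~\cite{Edmonds67},
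for which no deterministic polynomial time algorithm is known.
For noncommuting variables, $A$ is a matrix over the free skew field, and its rank there is
the {\em noncommutative rank}, or {\em nc-rank}.
We write $r := \ncrank A$ throughout.

The nc-rank is the value of an optimization problem.
Identify $A_i$ with the bilinear form $(x,y) \mapsto x^{\top}A_i y$.
A pair $(X,Y)$ of subspaces of $\KK^n$ is {\em vanishing}, written $X \perp Y$,
if $A_i(X,Y) = \{0\}$ for all $i$.
Its {\em cost} is $\codim X + \codim Y$.
\begin{Thm}[Fortin and Reutenauer~\cite{FR04}]\label{thm:FR}
The nc-rank of $A$ is the minimum cost of a vanishing pair.
\end{Thm}
Finding an optimal pair is the {\em maximum vanishing subspace problem} of~\cite{HH21}.
It is equivalent to finding an optimal shrunk subspace in the sense of~\cite{IQS17}.

Three approaches put the nc-rank in polynomial time.
Garg, Gurvits, Oliveira, and Wigderson~\cite{GGOW20} used operator scaling for $\KK = \QQ$.
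This analytic approach was developed further by Franks, Soma, and Goemans~\cite{FSG23}
and by Do\u{g}an, Sakabe, and Walter~\cite{DSW26}.
Ivanyos, Qiao, and Subrahmanyam~\cite{IQS17,IQS18} treated every field by
increasing the rank of a {\em blow-up} $\sum_i A_i \otimes Z_i$.
Hamada and Hirai~\cite{HH21} treated every field without blow-ups.
They applied a proximal point method on a CAT(0) space whose points are weighted chains of subspaces,
and proved that $O(n^{12}m^5\log nm)$ iterations suffice.

The known deterministic bounds for solving this problem exactly are polynomials of high degree,
and randomized algorithms have been proposed for that reason; see~\cite{FSG23,FJ26}.
These substitute random matrices $Z_i$ of order about $n$, which is enough by
Derksen and Makam~\cite{DM17}, and then work with a matrix of order about $n^2$.
Iwamasa~\cite{Iwamasa26} recently showed that order $s$ is enough if the coefficients have rank at most $s$.
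Over a large field, his randomized algorithm finds an optimal pair in
$O(mn^2s^2 + (ns)^{\omega} + (m+s^2)n^3)$ operations, which is $O(mn^4 + n^{2\omega} + n^5)$ in general.
Here and below, $\omega$ is a number with $2 < \omega \leq 3$ such that
$n \times n$ matrices over $\KK$ can be multiplied in $O(n^{\omega})$ operations.
One may take $\omega = 2.372$ for every field~\cite{ADVXXZ25},
and a recent preprint~\cite{OpenAI26} allows any $\omega > 9/4$ over $\mathbb{C}$.

Our main result is the following deterministic bound.
\begin{Thm}\label{thm:exact}
Over any field, the nc-rank $r$ of $A$ and an optimal vanishing pair can be computed
deterministically in
\[
O\bigl(m\,(n^{\omega}\log(r+2) + r^{\omega+1})\bigr) = O(mn^{\omega+1})
\]
field operations.
\end{Thm}
It is the exact case of an approximation scheme.
\begin{Thm}\label{thm:approx}
Over any field, given $0 < \epsilon \leq 1$, a vanishing pair of cost at most $(1+\epsilon)r$
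can be computed deterministically in
\[
O\bigl(m\,(n^{\omega}\log(2/\epsilon) + r^{\omega}/\epsilon)\bigr) = O(mn^{\omega}/\epsilon)
\]
field operations.
\end{Thm}
The algorithm uses no blow-up and no field extension.
Its analysis needs only Theorem~\ref{thm:FR} and fast Gaussian elimination.

\paragraph{Outline.}
The basic step is a {\em cancellation}.
It restricts one form $A_i$ to a pair $(X,Y)$ of subspaces, and replaces $X$ and $Y$ by the
left and right kernels of the restriction.
Cancelling $(\KK^n,\KK^n)$ by $A_1,\ldots,A_m$ in turn gives a vanishing pair of cost at most $2r$,
just as a maximal matching gives a 2-approximate vertex cover.
This is a greedy form of the factor-two bound in~\cite{FR04}.

To do better, we take $T$ copies $X_1,\ldots,X_T$ and $Y_1,\ldots,Y_T$ of $\KK^n$
and cancel every $X_p$ against every $Y_q$, moving through a $T \times T$ grid.
For bipartite graphs, this is a form of the rule of Kalyanasundaram and Pruhs~\cite{KP00}
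that assigns each request to a least loaded server.
The accumulated rank satisfies a discrete heat inequality on the grid.
It forces one of the pairs $(X_p,Y_q)$ to be optimal at some moment, once $T$ is of order $r^2$.

That grid has about $r^4$ cells, and the main work is to pass through it quickly.
We have two ways to treat a $\delta \times \delta$ square of cells.
The first is to {\em sweep} it: cancel all its cells by $A_1$, then all by $A_2$, and so on.
This takes $O(m)$ eliminations whatever $\delta$ is, but it introduces an error of order $\delta^2$.
The second is to subdivide the square and recurse.
All cancellations in the square take place in a subquotient, whose dimension $w$ we call its {\em width},
and the recursion is cheap when $w$ is small.
The algorithm subdivides if $w = O(\delta)$ and sweeps otherwise.
The key point is that a large width pays for the error of the sweep.
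We show that the accumulated rank stays above a fixed concave quadratic function,
and that near a square of width $w \gg \delta$ it exceeds this function by about $w\delta$.

Working with two chains of subspaces, and bringing them and one form $A_i$ to a common normal form,
are ideas of Hamada and Hirai~\cite{HH21}.
Recursion on subquotients of a flag is familiar from lattice reduction~\cite{NS16},
and comparison with a quadratic function is a standard device for parabolic equations.

The bound one would like is $O(mn^{\omega})$, the cost of one elimination for each coefficient matrix.
Theorem~\ref{thm:approx} attains it for every fixed $\epsilon$, and
Theorem~\ref{thm:exact} attains it up to a logarithm when $r \leq n^{\omega/(\omega+1)}$.
For $r$ close to $n$ we remain a factor $n$ away, and we do not know whether this factor can be removed.
Also, the factor $m$ multiplies our whole bound.
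Randomized methods can first compress the $m$ matrices, and can be faster when $m$ is large.

For $\KK = \QQ$, Hamada and Hirai could not rule out exponential growth in the bit-length of their subspaces.
They therefore reduced nc-singularity testing to computations over finite fields.
We show that cancellations cause no such growth.
The same estimate gives a Hadamard inequality for the nc-rank, and with it an explicit bound on the bit complexity.

\paragraph{Organization.}
Section~\ref{sec:pre} introduces cancellations and sweeps.
Section~\ref{sec:algorithm} describes the algorithm and proves Theorems~\ref{thm:exact} and~\ref{thm:approx}.
Section~\ref{sec:Q} treats the case $\KK = \QQ$.

\section{Preliminaries}\label{sec:pre}
For integers $a \leq b$, let $(a,b] := \{a+1,a+2,\ldots,b\}$.
We count arithmetic operations and zero tests in $\KK$.
Operations on indices are also counted, at unit cost.
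For matrices with $O(w)$ rows and columns, $O(w^{\omega})$ operations suffice to compute
a kernel, an inverse, or the lexicographically first maximal independent set of rows; see~\cite{DPS17}.

\subsection{Cancellation}
Let $B$ be a bilinear form on $V \times W$, and let $X \subseteq V$ and $Y \subseteq W$ be subspaces.
To {\em cancel} $(X,Y)$ by $B$ is to replace it by the pair
\[
X' := \{x \in X \mid B(x,Y) = \{0\}\}, \qquad Y' := \{y \in Y \mid B(X,y) = \{0\}\}.
\]
Then $B$ induces a nondegenerate pairing between $X/X'$ and $Y/Y'$.
The common dimension of these two spaces is the {\em rank} of the cancellation.

The next lemma compares a cancellation with a pair on which $B$ vanishes.
For a cancellation we have $e=0$; the general case is needed only in Section~\ref{sec:Q}.
\begin{Lem}\label{lem:potential}
Suppose that $B(X^*,Y^*) = \{0\}$, and let
\[
\mu(X,Y) := \dim X/(X \cap X^*) + \dim Y/(Y \cap Y^*).
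\]
Let $X' \subseteq X$ and $Y' \subseteq Y$ satisfy $B(X',Y) = B(X,Y') = \{0\}$ and $\dim X/X' = \dim Y/Y' = R$.
If the pairing induced on $X/X' \times Y/Y'$ has rank $R - e$, then
\[
\mu(X',Y') \leq \mu(X,Y) - (R-e).
\]
\end{Lem}
\begin{proof}
Let $s$ and $t$ be the dimensions of the images of $X \cap X^*$ in $X/X'$ and of $Y \cap Y^*$ in $Y/Y'$.
Then $\mu(X,Y) - \mu(X',Y') = 2R - s - t$.
The pairing vanishes on the product of the two images, so its rank $R-e$ is at most $(R-s)+(R-t)$.
\end{proof}

\subsection{Chains and sweeps}\label{subsec:chains}
A {\em chain} indexed by $I = (p_0,p_1]$ is a sequence of subspaces
$X_{p_0+1} \subseteq \cdots \subseteq X_{p_1}$, not necessarily distinct.
We store it as a {\em weighted basis}.
This consists of independent vectors $e_1,\ldots,e_k$ and weights $h_1 \leq \cdots \leq h_k$ in $I$ such that
\begin{equation}\label{eqn:weighted}
X_p = \spn\{e_a \mid h_a \leq p\} \qquad (p \in I).
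\end{equation}
Suppose that the ambient space has dimension at most $w$.
From any $O(w)$ weighted vectors satisfying (\ref{eqn:weighted}), we obtain a weighted basis by
sorting them by weight and taking the lexicographically first maximal independent set.
Hence each of the following takes $O(w^{\omega})$ operations, regardless of the length of the chain:
\begin{itemize}
\item restricting a chain to a subinterval of $I$;
\item joining two chains whose concatenation is a chain;
\item mapping a chain to a subquotient, or lifting it back.
\end{itemize}

We use the following form of the Bruhat decomposition.
A {\em partial permutation matrix} is a $0,1$ matrix with at most one $1$ in each row and each column.
\begin{Lem}[\cite{Malaschonok10}; see also {\cite[Section 6]{DPS17}}]\label{lem:LEU}
Given a matrix $M$ with at most $w$ rows and columns, one can compute in $O(w^{\omega})$ operations
a nonsingular lower triangular matrix $L$ and a nonsingular upper triangular matrix $U$ such that
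$LMU$ is a partial permutation matrix.
\end{Lem}

Let $(X_p)_{p \in I}$ and $(Y_q)_{q \in J}$ be chains in $V$ and $W$,
where $I = (p_0,p_1]$ and $J = (q_0,q_1]$.
Let $A_1,\ldots,A_m$ be bilinear forms on $V \times W$.
The {\em sweep} of $I \times J$ is the following sequence of cancellations:
\begin{quote}
For $i=1,\ldots,m$, go through all $(p,q) \in I \times J$ in lexicographic order, and cancel $(X_p,Y_q)$ by $A_i$.
\end{quote}
\begin{Lem}\label{lem:sweep}
After the sweep, $(X_p)_{p \in I}$ and $(Y_q)_{q \in J}$ are chains, and $X_p \perp Y_q$ for all $(p,q) \in I \times J$.
If $\dim V, \dim W \leq w$, then the resulting chains can be computed in $O(mw^{\omega})$ operations.
\end{Lem}
\begin{proof}
Subspaces only shrink, so a form that has been cancelled on $(X_p,Y_q)$ vanishes there from then on.
It remains to show that the pass for one form $B = A_i$ takes chains to chains
and can be computed in $O(w^{\omega})$ operations.

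Let $(e_a,h_a)_a$ and $(f_b,g_b)_b$ be weighted bases of the two chains.
Apply Lemma~\ref{lem:LEU} to $M = (B(e_a,f_b))$.
Replace $e_a$ by $\sum_{a' \leq a} L_{aa'}e_{a'}$ and $f_b$ by $\sum_{b' \leq b} U_{b'b}f_{b'}$.
Since the weights are sorted, these are weighted bases of the same chains.
Now $(B(e_a,f_b))$ is a partial permutation matrix.

During the pass, every $X_p$ and $Y_q$ stays spanned by a subset of these vectors.
Indeed, the cancellation at $(p,q)$ removes $e_a$ from $X_p$ and $f_b$ from $Y_q$
for each $(a,b)$ such that $B(e_a,f_b) = 1$, $e_a \in X_p$, and $f_b \in Y_q$.
Different pairs $(a,b)$ do not interact.
For a pair with $B(e_a,f_b) = 1$, the removals occur exactly at $(h_a + j, g_b + j)$ for $0 \leq j < k$, where
\[
k := \min\{p_1 + 1 - h_a,\ q_1 + 1 - g_b\}.
\]
So the pass adds $k$ to both $h_a$ and $g_b$, and a vector whose weight leaves its interval is discarded.
After sorting, the remaining vectors are weighted bases of the result.
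\end{proof}

\section{Algorithm}\label{sec:algorithm}

\subsection{Cancellation on a grid}
Let $T$ be a power of $4$.
We keep subspaces $X_1,\ldots,X_T$ and $Y_1,\ldots,Y_T$ of $\KK^n$, all equal to $\KK^n$ at the start.
A {\em cell} is an element $(p,q)$ of $(0,T]^2$.
A cancellation {\em at} this cell cancels $(X_p,Y_q)$ by one of the forms $A_i$.
\begin{Lem}\label{lem:upper}
After any sequence of cancellations at cells of $(0,t]^2$, the sum of their ranks equals
$\sum_p \codim X_p = \sum_q \codim Y_q$ and is at most $tr$.
\end{Lem}
\begin{proof}
The equalities are clear.
Let $(X^*,Y^*)$ be a vanishing pair of cost $r$, which exists by Theorem~\ref{thm:FR}.
The nonnegative quantity
\[
\sum_{p=1}^t \dim X_p/(X_p \cap X^*) + \sum_{q=1}^t \dim Y_q/(Y_q \cap Y^*)
\]
starts at $tr$.
By Lemma~\ref{lem:potential}, each cancellation decreases it by at least its rank.
\end{proof}
Let $\rho_0$ be the cost of the vanishing pair obtained by sweeping the single cell $(1,1)$.
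The case $t=1$ of the lemma and Theorem~\ref{thm:FR} give
\begin{equation}\label{eqn:rho0}
r \leq \rho_0 \leq 2r.
\end{equation}

A {\em square} is a set $S = (p_0,p_1] \times (q_0,q_1] \subseteq (0,T]^2$ whose {\em side}
$\delta = p_1 - p_0 = q_1 - q_0$ is a power of $4$ dividing $p_0$ and $q_0$.
The letters $p_0,p_1,q_0,q_1,\delta$ always refer to the square $S$ under discussion.
If $\delta > 1$, then $S$ has $16$ {\em children}, the squares of side $\delta/4$ contained in it.
We call $S$ {\em remote} if
\[
\max\{p_1,q_1\} \geq 4 \min\{p_1,q_1\}.
\]
We call it {\em inner} if it is not remote and $p_0,q_0 > 0$.
For each side $\delta$, at most five squares are neither remote nor inner.

At the moment when the algorithm enters $S$, define
\begin{align*}
X^+(S) &:= X_{p_1}, & X^-(S) &:= \{x \in X_{p_0+1} \mid x \perp Y_{q_1}\}, \\
Y^+(S) &:= Y_{q_1}, & Y^-(S) &:= \{y \in Y_{q_0+1} \mid X_{p_1} \perp y\}.
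\end{align*}
The subspaces will always form chains (Lemma~\ref{lem:invariant}), so
$X^-(S) \subseteq X^+(S)$ and $Y^-(S) \subseteq Y^+(S)$.
Each $A_i$ then induces a bilinear form on
\[
X^+(S)/X^-(S) \times Y^+(S)/Y^-(S).
\]
We call this product the {\em core} of $S$. Its dimension is the {\em width}
\[
w(S) := \dim X^+(S)/X^-(S) + \dim Y^+(S)/Y^-(S).
\]

\subsection{Multiscale cancellation for nc-rank}
The algorithm takes a parameter $0 < \epsilon \leq 1$.
\begin{description}
\item[Algorithm: Multiscale Cancellation]
\item[0:] Compute $\rho_0$. If $\rho_0 = 0$, then output $(\KK^n,\KK^n)$ and stop.
Otherwise let $\eta := \epsilon \rho_0/2$, and let $T$ be the least power of $4$ greater than $16/\epsilon^2$.
\item[1:] Set all $X_p$ and $Y_q$ to $\KK^n$, and call {\bf Visit}$((0,T]^2)$.
\item[2:] Output a recorded pair of minimum cost.
\end{description}
\begin{description}
\item[Procedure: Visit$(S)$]
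\item[1:] Declare $S$ {\em terminal} if $\delta = 1$, or $S$ is remote, or $S$ is inner and $w(S) > 7\eta\delta$.
\item[2:] If $S$ is terminal, then sweep $S$ and record the pair $(X_{p_1},Y_{q_1})$.
\item[3:] Otherwise, visit the children of $S$ in lexicographic order of their cells $(p_0+1,q_0+1)$.
\end{description}
The terminal squares partition the grid.
A square that is not visited is properly contained in a terminal square.

Let $\Lambda$ denote the union of the terminal squares swept so far.
A {\em moment} will mean a point of the run outside of the sweeps.
\begin{Lem}\label{lem:invariant}
When a square $S$ is entered, $\Lambda \cap ((0,p_1] \times (0,q_1])$ is the complement of $S$ in $(0,p_1] \times (0,q_1]$.
Moreover, the following hold at every moment.
\begin{itemize}
\item[{\rm (1)}] If $(p,q) \in \Lambda$, then $(0,p] \times (0,q] \subseteq \Lambda$.
\item[{\rm (2)}] If $(p,q) \in \Lambda$, then $X_p \perp Y_q$.
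\item[{\rm (3)}] $X_1 \subseteq X_2 \subseteq \cdots \subseteq X_T$ and $Y_1 \subseteq Y_2 \subseteq \cdots \subseteq Y_T$.
\end{itemize}
\end{Lem}
\begin{proof}
The first claim follows by induction on the depth of $S$, because
a cell of $(0,p_1] \times (0,q_1]$ outside $S$ lies either outside the parent of $S$ or in an earlier child of the parent.
It implies (1).

We prove (2) and (3) by induction on the sweeps. Consider the sweep of $S$.
By Lemma~\ref{lem:sweep}, (2) holds afterwards on $S$, and the subspaces indexed by $(p_0,p_1]$ form a chain.
Subspaces only shrink, so (2) persists on the old cells, and so does $X_{p_1} \subseteq X_{p_1+1}$ if $p_1<T$.
If $p_0 > 0$, then $X_{p_0} \perp Y_q$ for all $q \leq q_1$ before the sweep.
Hence no cancellation in $S$ removes a vector of $X_{p_0}$ from $X_{p_0+1}$, and $X_{p_0} \subseteq X_{p_0+1}$ persists.
The argument for the $Y_q$ is symmetric.
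\end{proof}
In particular, every recorded pair is vanishing.
Let $\rho$ be the cost of the output.
The first terminal square is the cell $(1,1)$, so $r \leq \rho \leq \rho_0$.

The analysis consists of three propositions.
\begin{Prop}\label{prop:error}
The sum of the ranks of all cancellations in step {\rm 1} is greater than $(\rho - \eta)T$.
\end{Prop}
\begin{Prop}\label{prop:implementation}
The algorithm can be implemented in $O(m(n^{\omega} + \sum_S w(S)^{\omega}))$ operations,
where $S$ ranges over the visited squares that are not terminal.
\end{Prop}
An {\em antidiagonal} is the set of all squares with given values of $\delta$ and $p_0 + q_0$.
\begin{Prop}\label{prop:width}
The widths of the visited inner squares on an antidiagonal sum to at most $64r$.
\end{Prop}
Their proofs occupy Section~\ref{subsec:proofs}. We first deduce the main theorems.

\begin{proof}[Proof of Theorems~\ref{thm:exact} and~\ref{thm:approx}]
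We may assume $\rho_0 > 0$.
Proposition~\ref{prop:error} and Lemma~\ref{lem:upper} give $(\rho - \eta)T < rT$.
Together with (\ref{eqn:rho0}), this yields
\begin{equation}\label{eqn:quality}
\rho < r + \eta \leq (1+\epsilon)r.
\end{equation}

Next we estimate the sum in Proposition~\ref{prop:implementation}.
A nonterminal square is not remote.
There are $O(\log T)$ squares that are neither remote nor inner, and each has width at most $2n$.
They contribute $O(n^{\omega}\log(2/\epsilon))$.

A nonterminal inner square of side $\delta$ has width at most $7\eta\delta$,
and there are fewer than $2T/\delta$ antidiagonals for this side.
By Proposition~\ref{prop:width}, the nonterminal inner squares contribute at most
\[
\sum_{\delta = 4,16,64,\ldots} \frac{2T}{\delta} \cdot 64r \cdot \min\{7\eta\delta,\, 64r\}^{\omega-1}.
\]
Since $\omega > 2$, the terms increase geometrically up to $\delta = 64r/(7\eta)$ and decrease geometrically beyond it.
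So the sum is $O(T\eta r^{\omega-1})$.
This is $O(r^{\omega}/\epsilon)$, because $T \leq 64/\epsilon^2$ and $\eta \leq \epsilon r$.
Theorem~\ref{thm:approx} follows.

For Theorem~\ref{thm:exact}, choose $\epsilon := 1/\rho_0$ after computing $\rho_0$.
Then $\eta = 1/2$, so $\rho = r$ by (\ref{eqn:quality}). Also $1/\epsilon \leq 2r$.
\end{proof}

\subsection{Proofs of Propositions~\ref{prop:error}, \ref{prop:implementation}, and \ref{prop:width}}\label{subsec:proofs}
The first lemma compares the core of a square with the subspaces to its left.
It has a symmetric version, in which $X$ and $p$ are exchanged with $Y$ and $q$.
\begin{Lem}\label{lem:stack}
Let $S$ be a visited square, and let $1 \leq p \leq p_0$.
Let $X$ be the value of $X_p$ at any moment when $(p,q_1) \in \Lambda$.
Then $X \subseteq X^-(S)$.
\end{Lem}
\begin{proof}
When $S$ is entered, we have $(p,q_1) \in \Lambda$, and so $X_p \subseteq X^-(S)$ by Lemma~\ref{lem:invariant}.
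Since $X_p$ only shrinks, this covers all later moments as well.

Suppose that the given moment comes before $S$ is entered.
At that moment, $X \subseteq X_{p_0+1}$ and $X \perp Y_q$ for all $q \leq q_1$.
The latter property persists.
Until $S$ is entered, $X_{p_0+1}$ is cancelled only against subspaces $Y_q$ with $q \leq q_0$, by Lemma~\ref{lem:invariant}~(1).
Hence $X \subseteq X_{p_0+1}$ persists too, and $X \subseteq X^-(S)$.
\end{proof}

\paragraph{Proof of Proposition~\ref{prop:error}.}
Draw the cell $(p,q)$ as the unit square $[p-1,p] \times [q-1,q]$ in the plane.
The unit segments on the boundaries of the terminal squares form a connected plane graph $G$,
whose bounded faces are the terminal squares.
We first define a function $\Phi$ on the vertices of $G$ that measures the accumulated rank.

Consider an edge of $G$ from $(p-1,q)$ to $(p,q)$.
There is a period during which the cells of $\Lambda$ with first coordinate $p$ are exactly $(p,1),\ldots,(p,q)$.
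The subspace $X_p$ is constant in this period, and we label the edge by $\codim X_p$.
Symmetrically, we label an edge from $(p,q-1)$ to $(p,q)$ by the corresponding value of $\codim Y_q$.

For a terminal square, the sum of the labels on its upper side exceeds the sum on its lower side by the total rank of its sweep.
The same is true of its right and left sides.
Hence there is a unique function $\Phi$ with $\Phi(0,0) = 0$ that increases by the label along each edge, going right or up.
It is zero on the two axes. It is nonnegative, by induction over the terminal squares.
Finally, $\Phi(T,T)$ is the sum of the ranks of all cancellations.

Let $S$ be any visited square. Name three of its corners
\[
a := (p_0,q_1), \qquad b := (p_1,q_0), \qquad c := (p_1,q_1).
\]
Let $(X(S),Y(S))$ be the value of $(X_{p_1},Y_{q_1})$ when the visit of $S$ ends.
This pair is recorded by the last terminal square in $S$, so
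\begin{equation}\label{eqn:cost}
\codim X(S) + \codim Y(S) \geq \rho.
\end{equation}
The labels on the upper side $ac$ are the codimensions of $X_{p_0+1},\ldots,X_{p_1}$ at the end of the visit.
They are nonincreasing by Lemma~\ref{lem:invariant}~(3). The right side $bc$ is similar.
Thus $\Phi$ is concave along each of these two sides, and
\begin{equation}\label{eqn:sides}
\Phi(c) - \Phi(a) \geq \delta \codim X(S), \qquad \Phi(c) - \Phi(b) \geq \delta \codim Y(S).
\end{equation}

Put $\gamma := \eta/4$. Define a comparison function $\phi$ and the {\em slack} $\sigma$ by
\[
\phi(p,q) := \frac{\rho - 2\gamma}{2}(p+q) - \gamma(p-q)^2 - \frac{\rho^2}{2\gamma},
\qquad \sigma := \Phi - \phi.
\]
The number $\rho$ is known only at the end of the run, but it is used only in the analysis.
It suffices to prove $\sigma(T,T) \geq 0$.
Indeed, $2\rho^2/\eta \leq 2\rho_0^2/\eta = 8\eta/\epsilon^2 < \eta T/2$, and therefore
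\[
\phi(T,T) = (\rho - \eta/2)T - 2\rho^2/\eta > (\rho - \eta)T.
\]

Far from the diagonal, the slack is automatically large.
Let $(p,q)$ be a vertex with $p \geq 4q$ or $q \geq 4p$, and let $k := |p-q|$.
Then $p + q \leq 2k$. Since $\Phi \geq 0$, we obtain
\begin{equation}\label{eqn:far}
\sigma(p,q) \geq \gamma k^2 - \rho k + \frac{\rho^2}{2\gamma}
= \frac{\gamma k^2}{2} + \frac{(\gamma k - \rho)^2}{2\gamma} \geq \frac{\gamma k^2}{2}.
\end{equation}
In particular, $\sigma \geq 0$ on the axes.

We prove the following statements for every terminal square $S$, by induction in the order of the sweeps.
\begin{itemize}
\item[(A)] $\sigma \geq 0$ on the boundary of $S$.
\item[(B)] Suppose that $\delta > 1$. Let $v$ be the vertex of $ac$ at distance $s$ from $a$,
or the vertex of $bc$ at distance $s$ from $b$. Then $\sigma(v) \geq 2\gamma s\delta$.
\end{itemize}
The left and lower sides of $S$ are covered by the axes and the boundaries of earlier terminal squares.
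So $\sigma \geq 0$ there, and in particular at $a$ and $b$.
By (\ref{eqn:cost}) and (\ref{eqn:sides}), we have $2\Phi(c) - \Phi(a) - \Phi(b) \geq \rho\delta$.
On the other hand, $2\phi(c) - \phi(a) - \phi(b) = (\rho - 2\gamma)\delta + 2\gamma\delta^2$.
Hence
\begin{equation}\label{eqn:step}
2\sigma(c) \geq \sigma(a) + \sigma(b) - 2\gamma\delta(\delta - 1).
\end{equation}
This proves (A) if $\delta = 1$.

Let $\delta > 1$. We show below that
\begin{equation}\label{eqn:reserve}
\sigma(a) + \sigma(b) \geq 8\gamma\delta^2.
\end{equation}
Given this, (\ref{eqn:step}) yields $\sigma(c) \geq 3\gamma\delta^2$.
Along each of the sides $ac$ and $bc$, the function $\Phi$ lies on or above its chord,
while $\phi$ exceeds its chord by $\gamma s(\delta - s)$.
Therefore
\[
\sigma(v) \geq \frac{s}{\delta}\,\sigma(c) - \gamma s(\delta - s) \geq 2\gamma s\delta.
\]
This is (B), and it completes (A).

To prove (\ref{eqn:reserve}), we distinguish three cases.
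If $S$ is inner, let $S_a$ and $S_b$ be the squares of side $\delta$ whose upper right corners are $a$ and $b$.
They are the left and lower neighbors of $S$.

\medskip\noindent
{\em Case 1: $S$ is remote.}
By symmetry, assume $p_1 \geq 4q_1$.
Then $p_1 \geq 4q_0$ and $p_1 - q_0 \geq 3q_1 + \delta \geq 4\delta$.
So $\sigma(b) \geq 8\gamma\delta^2$ by (\ref{eqn:far}).

\medskip\noindent
{\em Case 2: $S$ is inner, and $S_a$ or $S_b$ is not visited.}
By symmetry, assume that $S_b$ is not visited.
Then it lies in an earlier terminal square $\hat S$ of side at least $4\delta$.
Since $\hat S$ shares no cell with $S$, the upper side of $\hat S$ contains the upper side of $S_b$.
Thus $b$ lies on the upper side of $\hat S$, at distance at least $\delta$ from its left end.
By (B) for $\hat S$, we have $\sigma(b) \geq 2\gamma \cdot \delta \cdot 4\delta = 8\gamma\delta^2$.

\medskip\noindent
{\em Case 3: $S$ is inner, and both $S_a$ and $S_b$ are visited.}
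Both visits end before $S$ is entered. Put
\[
\alpha := \codim X(S_a), \qquad \beta := \codim Y(S_b).
\]
Lemma~\ref{lem:stack} gives $X(S_a) \subseteq X^-(S)$ and $Y(S_b) \subseteq Y^-(S)$.
The subspace $X_{p_1}$ does not change between the visits of $S_b$ and $S$, so $X^+(S) = X(S_b)$.
Likewise, $Y^+(S) = Y(S_a)$.
By (\ref{eqn:cost}) for $S_b$ and $S_a$, we get
\[
\codim X^+(S) \geq \rho - \beta, \qquad \codim Y^+(S) \geq \rho - \alpha.
\]
Consequently,
\begin{equation}\label{eqn:width}
w(S) \leq \bigl(\alpha - (\rho - \beta)\bigr) + \bigl(\beta - (\rho - \alpha)\bigr) = 2(\alpha + \beta - \rho).
\end{equation}

Let $a' := (p_0 - \delta, q_1)$ be the upper left corner of $S_a$,
and let $b' := (p_1, q_0 - \delta)$ be the lower right corner of $S_b$.
By (\ref{eqn:sides}) for $S_a$ and $S_b$,
\[
\Phi(a) + \Phi(b) - \Phi(a') - \Phi(b') \geq \delta(\alpha + \beta).
\]
With $k := p_1 - q_1$, the values of $p - q$ at $a',a,b,b'$ are $k - 2\delta$, $k-\delta$, $k + \delta$, $k + 2\delta$. Hence
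\[
\phi(a) + \phi(b) - \phi(a') - \phi(b') = (\rho - 2\gamma)\delta + 6\gamma\delta^2.
\]
The vertices $a'$ and $b'$ lie on the boundaries of earlier terminal squares, so $\sigma(a'),\sigma(b') \geq 0$.
Subtracting and using (\ref{eqn:width}), we obtain
\[
\sigma(a) + \sigma(b) \geq \delta(\alpha + \beta - \rho) - 6\gamma\delta^2 \geq \frac{\delta\, w(S)}{2} - 6\gamma\delta^2.
\]
Since $S$ is terminal and inner with $\delta>1$, we have $w(S) > 7\eta\delta = 28\gamma\delta$.
This gives (\ref{eqn:reserve}) and finishes the proof. \qed

\paragraph{Proof of Proposition~\ref{prop:implementation}.}
Consider the visit of a square $S$.
Since $X^-(S) \perp Y^+(S)$ and $X^+(S) \perp Y^-(S)$, all cancellations in $S$ preserve the inclusions
\[
X^-(S) \subseteq X_p \subseteq X^+(S), \qquad Y^-(S) \subseteq Y_q \subseteq Y^+(S) \qquad ((p,q) \in S).
\]
They also commute with passing to the core of $S$.
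For a child $S'$ of $S$, we have $X^-(S) \subseteq X^-(S')$ and $Y^-(S) \subseteq Y^-(S')$.
Thus the core of $S'$ can be computed inside the core of $S$, and the whole visit can be carried out in the core of $S$.

Accordingly, the call for $S$ receives the $m$ forms and weighted bases of
$(X_p)_{p \in (p_0,p_1]}$ and $(Y_q)_{q \in (q_0,q_1]}$,
all expressed in the core of its parent (in $\KK^n \times \KK^n$ for the first call).
In the same coordinates, it returns the two updated chains and a pair of minimum cost among those recorded in $S$.
Costs can be compared inside a core, because lifting changes all dimensions by a constant.

Let $w$ be the dimension of the space that the call receives. The call does the following.
\begin{enumerate}
\item It computes $X^-(S)$ and $Y^-(S)$, each an intersection of $m$ kernels.
It then expresses the forms and the two chains in the core of $S$.
\item If $w(S) = 0$, then the subspaces $X_p$ of $S$ are all equal, and so are the $Y_q$.
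No cancellation in $S$ changes anything, and every pair recorded in $S$ is $(X^+(S),Y^+(S))$.
The call returns at once.
\item Otherwise, if $S$ is terminal, it sweeps $S$ by Lemma~\ref{lem:sweep}.
If $S$ is not terminal, it splits each chain into four parts, calls the $16$ children, and joins the parts again.
Joining is possible by Lemma~\ref{lem:invariant}~(3).
\item It lifts the chains and the best pair from the core of $S$.
\end{enumerate}
Apart from the recursive calls, this takes $O(mw^{\omega})$ operations; see Section~\ref{subsec:chains}.
Step 0 of the algorithm and the first call cost $O(mn^{\omega})$.
Every other call is one of the $16$ calls made by a nonterminal square $S$ of positive width, and has $w = w(S)$. \qed

\paragraph{Proof of Proposition~\ref{prop:width}.}
First let $S$ be a visited inner square, and let $t$ be the least power of $4$ with $t \geq \max\{p_1,q_1\}$.
Since $S$ is not remote and $p_0 \geq \delta$, we have
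\[
t < 4\max\{p_1,q_1\} < 16 p_1 \leq 32 p_0.
\]
The algorithm completes the square $(0,t]^2$ before it sweeps any cell outside it.
Hence, when $S$ is entered, Lemmas~\ref{lem:invariant}~(3) and~\ref{lem:upper} give
\[
p_0 \codim X_{p_0} \leq \sum_p \codim X_p \leq tr.
\]
By Lemma~\ref{lem:stack}, $X_{p_0} \subseteq X^-(S)$ at this moment. So $\codim X^-(S) \leq 32r$.

Now let $S_1,\ldots,S_k$ be the visited inner squares on an antidiagonal, listed from left to right.
Let $(p,q)$ be the lower right corner of $S_j$, where $j<k$.
Then $S_{j+1}$ has $p_0 \geq p$ and $q_1 \leq q$.
When $S_j$ is entered, $(p,q) \in \Lambda$ and $X_p = X^+(S_j)$.
Lemmas~\ref{lem:invariant}~(1) and~\ref{lem:stack} therefore give $X^+(S_j) \subseteq X^-(S_{j+1})$.
It follows that
\[
\sum_{j=1}^k \dim X^+(S_j)/X^-(S_j) \leq \codim X^-(S_1) \leq 32r.
\]
The same bound holds for $Y$, by symmetry. \qed

\section{Nc-rank over $\QQ$}\label{sec:Q}
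In this section, the $A_i$ are integer matrices, not all zero.
Let $N \geq 2$ be an upper bound on their spectral norms.
If the entries have absolute value at most $D$, then we may take $N = \max\{2,nD\}$.

For a subspace $X$ of $\QQ^n$, let $X_{\ZZ} := X \cap \ZZ^n$.
The {\em height} $H(X)$ is the covolume of the lattice $X_{\ZZ}$ in its real span~\cite{Schmidt67}, with $H(\{0\}) := 1$.
By the Cauchy--Binet formula, $H(X)^2$ is the sum of the squares of the maximal minors of a basis of $X_{\ZZ}$.
Hence $H(X) \geq 1$, and every entry of the reduced echelon basis of $X$ is a ratio of
two integers of absolute value at most $H(X)$.

Consider a cancellation of rank $R$ that takes $(X,Y)$ to $(X',Y')$.
The form induces a nondegenerate integer pairing between the free abelian groups
$X_{\ZZ}/X'_{\ZZ}$ and $Y_{\ZZ}/Y'_{\ZZ}$.
Let $\Delta \geq 1$ be the absolute value of its determinant, with $\Delta := 1$ if $R = 0$.
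\begin{Lem}\label{lem:height}
$\Delta\, H(X')H(Y') \leq N^{R} H(X)H(Y)$.
\end{Lem}
\begin{proof}
Project $X_{\ZZ}$ orthogonally onto the orthogonal complement of $X'$ in the real span of $X$.
The image is a lattice of rank $R$ and covolume $H(X)/H(X')$. Do the same for $Y$.
The projections do not change the values of the form, since it vanishes on $X' \times Y$ and on $X \times Y'$.
In orthonormal bases of the two complements, the form has spectral norm at most $N$,
and so its determinant has absolute value at most $N^R$.
Changing to bases of the two lattices multiplies this by the product of their covolumes.
\end{proof}

Multiply these inequalities over all cancellations performed so far in step~1 of the algorithm.
All heights are initially $1$, so Lemma~\ref{lem:upper} gives
\begin{equation}\label{eqn:product}
\Bigl(\prod \Delta\Bigr) \prod_{p=1}^T H(X_p) \prod_{q=1}^T H(Y_q) \leq N^{Tr}.
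\end{equation}
For the choice $\epsilon = 1/\rho_0$, we have $T = O(r^2)$. We obtain the following.
\begin{Thm}\label{thm:bit}
In the algorithm of Theorem~\ref{thm:exact}, the reduced echelon bases of all subspaces $X_p$ and $Y_q$
have entries of bit-length $O(r^3\log N)$ throughout the run.
\end{Thm}
Thus one may store these bases and perform the $mT^2$ cancellations one at a time by exact elimination~\cite{Edmonds67}.
This finds an optimal vanishing pair over $\QQ$ with a number of arithmetic operations polynomial in $m$ and $n$,
on numbers of polynomial bit-length.
A polynomial bit bound was known for the blow-up algorithm of~\cite{IQS18},
and was left open for the iteration on chains of subspaces in~\cite{HH21}.

If only the value $r$ is wanted, it is faster to work modulo small primes.
For a prime $\ell$, let $r_{\ell}$ be the nc-rank of $A$ over $GF(\ell)$.
Hamada and Hirai~\cite[Section 4]{HH21} bounded the loss at a single prime by estimating the coefficients of blow-up determinants.
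Inequality (\ref{eqn:product}) treats all primes at once.
\begin{Thm}\label{thm:Hadamard}
We have $r_{\ell} \leq r$ for every prime $\ell$, and
\[
\prod_{\ell} \ell^{\,r - r_{\ell}} \leq N^r.
\]
\end{Thm}
\begin{proof}
Let $\bar X$ be the image of $X_{\ZZ}$ in $GF(\ell)^n$.
It has the same dimension as $X$, because $X_{\ZZ}$ is a direct summand of $\ZZ^n$.
So a vanishing pair over $\QQ$ reduces to a vanishing pair of the same cost, and $r_{\ell} \leq r$.

Run the algorithm over $\QQ$ with parameter $\epsilon$, and let $\Phi^*$ be the sum of the ranks of its cancellations.
For a cancellation of rank $R$, the pairing induced on $\bar X/\bar X' \times \bar Y/\bar Y'$
is the reduction of the integer pairing above.
Its rank is at least $R - v_{\ell}(\Delta)$, where $v_{\ell}$ is the $\ell$-adic valuation.
Repeat the proof of Lemma~\ref{lem:upper} for the subspaces $\bar X_p, \bar Y_q$ and an optimal vanishing pair over $GF(\ell)$,
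now using Lemma~\ref{lem:potential} with $e \leq v_{\ell}(\Delta)$. This gives
\[
\Phi^* - \sum v_{\ell}(\Delta) \leq T r_{\ell},
\]
where the sum is over all cancellations.
By Proposition~\ref{prop:error}, $\Phi^* > (\rho - \eta)T \geq (1-\epsilon)rT$.
Hence, by (\ref{eqn:product}), every finite set $P$ of primes satisfies
\[
\sum_{\ell \in P} \bigl((1-\epsilon)r - r_{\ell}\bigr) \log \ell \leq \frac{1}{T}\sum \log \Delta \leq r \log N.
\]
Let $\epsilon$ tend to zero.
\end{proof}
Equality holds when $m=1$, $A_1 = \ell I$, and $N = \ell$.

In the final statement, $\omega$ is the exponent of a matrix multiplication algorithm with integer coefficients,
and $\tilde O$ hides factors polynomial in $\log(mn\log N)$.
\begin{Cor}\label{cor:bits}
The nc-rank of $A$ over $\QQ$ can be computed deterministically in $\tilde O(mn^{\omega+2}\log N)$ bit operations.
\end{Cor}
\begin{proof}
By Theorem~\ref{thm:Hadamard}, at most $n\log_2 N$ primes have $r_{\ell} < r$.
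So $r$ is the maximum of $r_{\ell}$ over the first $\lfloor n\log_2 N \rfloor + 1$ primes.
These primes have $O(\log(2n\log_2 N))$ bits.
A remainder tree reduces one entry modulo all of them in $\tilde O(n\log N)$ bit operations~\cite[Chapter 10]{vzGG13}.
Now apply Theorem~\ref{thm:exact} over each $GF(\ell)$.
\end{proof}

\end{document}
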